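\documentclass[12pt,leqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\divdiv}{\operatorname{div}\operatorname{div}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

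\title[Singular minimizers in three dimensions]{Singular minimizers of uniformly convex Hessian-dependent functionals in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that smooth, uniformly convex functionals of the Hessian can have singular minimizers in dimension three, the lowest dimension possible. Our minimizers have unbounded Hessian, which blows up like a logarithm or like a small negative power of the distance to the origin. The previous example, due to Bhattacharya \& Skorobogatova, is five-dimensional and of class $C^{1,1}$. As a by-product, we obtain a non-Lipschitz minimizer from $\R^3$ to $\R^3$ of a smooth, uniformly convex functional of the gradient.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain. We study scalar minimizers of
\begin{equation}\label{eq:energy}
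 \mathcal E_F(v;\Omega)=\int_\Omega F(D^2v)\dd x,
\end{equation}
where $F\in C^\infty(\Sym(n))$ and there are constants $0<\lambda\leq\Lambda$ such that
\begin{equation}\label{eq:ell}
 \lambda|E|^2\leq D^2F(M)[E,E]\leq\Lambda|E|^2
 \qquad\text{for all }M,E\in\Sym(n).
\end{equation}
By convexity, $v\in W^{2,2}(\Omega)$ minimizes \eqref{eq:energy} for its own boundary data exactly when
\begin{equation}\label{eq:EL}
 \int_\Omega DF(D^2v):D^2\varphi\dd x=0
 \qquad\text{for all }\varphi\in C_c^\infty(\Omega).
\end{equation}
Such energies serve as models in second-gradient elasticity and in the study of Hamiltonian stationary Lagrangian graphs; we refer to \cite{BS26} for this background.

The corresponding first-order scalar problem has only smooth minimizers, by the theorem of De Giorgi and Nash \cite{DG57,Nash58}. For \eqref{eq:energy}, the same is true when $n=2$: minimizers have H\"older continuous Hessian by Ne\v{c}as \cite[Th\'eor\`eme 3]{Nec67}, and are then smooth by Bhattacharya \& Warren \cite{BW21}. In all dimensions, Bhattacharya \& Skorobogatova \cite{BS25} showed that minimizers with bounded Hessian are smooth off a set of dimension at most $n-p_0$, for some $p_0\in(2,3)$. In \cite{BS26} they gave the first singular minimizer. It is the $C^{1,1}$ function on $\R^5$ obtained by dividing Cartan's cubic by $|x|$.

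This leaves two questions: whether singularities occur in dimensions three and four, and whether the Hessian of a minimizer must be locally bounded. Our main result answers both.

\begin{theorem}\label{thm:main}
There exist $g\in C^\infty(\mathbb S^2)$ and constants $\alpha_0>0$, $0<\lambda\leq\Lambda$ with the following property. For $\alpha\in[0,\alpha_0]$, let
\begin{equation}\label{eq:u}
 u(x)=\begin{cases}
 |x|^{2-\alpha}\bigl(1+\alpha\, g(x/|x|)\bigr),&\alpha>0,\\[2pt]
 |x|^2\bigl(\log|x|-g(x/|x|)\bigr),&\alpha=0.
 \end{cases}
\end{equation}
Then there is $F\in C^\infty(\Sym(3))$ satisfying \eqref{eq:ell} for which $u$ solves \eqref{eq:EL} on $B_1\subset\R^3$. Moreover,
\begin{equation}\label{eq:min}
 \mathcal E_F(u+\varphi;B_1)-\mathcal E_F(u;B_1)\geq\frac\lambda2\int_{B_1}|D^2\varphi|^2\dd x
 \qquad\text{for all }\varphi\in W^{2,2}_0(B_1),
\end{equation}
so $u$ is the unique minimizer for its smooth boundary data.
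\end{theorem}

We take $\alpha_0$ so small that $1+\alpha g>0$. Then $D^2u$ is unbounded in every case. If $\alpha>0$, then $D^2u\notin L^{3/\alpha}(B_1)$, and $u\notin C^{1,\beta}$ for $\beta>1-\alpha$.

Write $\Sing(u)$ for the set of points having no neighborhood in which $u$ is $C^2$. Adding variables gives singular sets of codimension three.

\begin{corollary}\label{cor:dim}
For every $n\geq3$ there are $F\in C^\infty(\Sym(n))$ satisfying \eqref{eq:ell} and a minimizer $u\in W^{2,2}(B_1)$ with
\[
 \Sing(u)=(\{0\}\times\R^{n-3})\cap B_1.
\]
Consequently, all minimizers of all functionals \eqref{eq:energy}--\eqref{eq:ell} are smooth if and only if $n\leq2$.
\end{corollary}

In \cite{BS26} it is asked for which $p\leq5$ the singular set of every minimizer has dimension at most $n-p$. Corollary \ref{cor:dim} shows that $p\leq3$ is necessary.

\begin{remark}
We do not decide whether a minimizer with \emph{bounded} Hessian can be singular when $n=3$ or $4$. Within that class, the example of \cite{BS26} remains the one of lowest dimension. We also make no attempt to optimize $\alpha_0$.
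\end{remark}

It is natural to compare with maps $\R^n\to\R^m$ that minimize smooth, uniformly convex functionals of the gradient. Singular examples were found by Ne\v{c}as \cite{Nec77} in high dimensions, by \v{S}ver\'ak \& Yan \cite{SY00} for $(n,m)=(3,5)$, and by Mooney \& Savin \cite{MS16} for $(n,m)=(3,2)$. All of these are Lipschitz. \v{S}ver\'ak \& Yan \cite{SY02} also constructed non-Lipschitz minimizers, for $(n,m)=(3,5)$ and $(4,3)$ among other cases. To our knowledge, the following is the first non-Lipschitz example with $n=m=3$.

\begin{corollary}\label{cor:vec}
Let $u$ be as in \eqref{eq:u}, with $\alpha\in(0,\alpha_0]$. There is a smooth, uniformly convex function $\widetilde F$ on $\R^{3\times3}$ with bounded second derivatives such that the $(1-\alpha)$-homogeneous map $Du$ minimizes $\int_{B_1}\widetilde F(Dv)\dd x$ among all $v\in Du+W^{1,2}_0(B_1;\R^3)$.
\end{corollary}

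\subsection*{Overview of proof \& structure of paper}
As in \cite{SY00,MS16,BS26}, we prescribe the tangent planes of the integrand along the image of the candidate's Hessian, check that they separate quadratically, and extend. In \cite{SY00,BS26} these planes come from a quadratic null Lagrangian. We instead follow the idea of \cite{MS16} of starting from a rotationally symmetric solution of a degenerate problem and perturbing it. Playing the degeneracies of two solutions against each other is also the mechanism of \cite[Section 4]{BS26}.

Our candidate, introduced in Section \ref{sec:id}, is a smoothed version of
\[
 \tfrac12(z^2+a|y|^2)\log\max\{|y|,|z|\},\qquad (y,z)\in\R^2\times\R.
\]
Its Hessian is zero-homogeneous modulo the matrix $Q_a=\diag(a,a,1)$. In Section \ref{sec:stress} we construct a zero-homogeneous stress field orthogonal to $Q_a$, with vanishing double divergence, which separates quadratically along this Hessian. For $a=0$ the field is explicit, and the separation degenerates only on an equatorial band and on a polar cap. The key point is that a small $a>0$ removes both degeneracies at first order. In Section \ref{main} we extend, add convexity in the direction $Q_a$, and deform the logarithm into a power.

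\section{Notation}\label{sec:not}
We write $x=(y,z)\in\C\times\R=\R^3$ and
\[
 y=\rho e^{i\phi},\qquad t=z/\rho,\qquad r=|x|,\qquad \omega=x/r .
\]
The group $\cG=O(2)\times O(1)$ acts on $(y,z)$, and on matrices by conjugation. The trace-free part of $M$ is $M^\circ\in\Sym_0(3)$. Positive constants $c,C$ may change from line to line.

Let $\PP$ be the real projective plane with its usual distance $d$. We identify maps on $\PP$ with even, zero-homogeneous maps on $\R^3\setminus\{0\}$. Points of $\PP$ are written $(t,\phi)$ with $t\in[0,\infty]$. Near the pole $t=\infty$ we use the chart $w=e^{i\phi}/t$. Near the equator $t=0$ we allow negative $t$, and identify $(t,\phi)$ with $(-t,\phi+\pi)$.

Let $\Sigma,N$ be smooth maps from $\PP$ to a Euclidean space such that the one-form $\ip\Sigma{\mathrm dN}$ is closed. Then it equals $\mathrm df$ for a smooth function $f$ on $\PP$, and we define the \emph{separation}
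\begin{equation}\label{eq:sep}
\begin{split}
 \cD[\Sigma,N](\omega,\omega')&=f(\omega')-f(\omega)-\ip{\Sigma(\omega)}{N(\omega')-N(\omega)}\\
 &=\int_\omega^{\omega'}\ip{\Sigma-\Sigma(\omega)}{\mathrm dN},
\end{split}
\end{equation}
where the integral is along any path. It is bilinear in $(\Sigma,N)$ and satisfies $|\cD|\leq Cd^2$.

We call $\cD$ \emph{strict} at a pair $\omega\neq\omega'$ if $\cD(\omega,\omega')>0$. We call it strict at $(\omega,\omega)$ if the Hessian of $\cD(\omega,\cdot)$ at $\omega$ is positive definite. By Taylor's theorem, if $\cD$ is strict at every point of a compact subset of $\PP\times\PP$, then $\cD\geq cd^2$ on a neighborhood of that set.

We give $\mathbb E=\R\times\C\times\C$ the inner product
\[
 \ip{(A,S,Z)}{(X,P,Y)}=AX+\operatorname{Re}(\bar SP)+\tfrac12\operatorname{Re}(\bar ZY).
\]
A \emph{profile} is a triple $(U_0,U_1,U_2)$ of real functions of $t\geq0$ such that $(U_0,U_1e^{i\phi},U_2e^{2i\phi})$ is a smooth map $\PP\to\mathbb E$. We identify the triple with this map. A smooth triple is a profile if each $U_k$ equals a polynomial with the parity of $k$ near $t=0$, and equals $t^{-k}$ times a polynomial in $t^{-2}$ for large $t$.

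\section{Key identities for the candidate}\label{sec:id}
Fix a smooth function $\chi$ with $\chi=1$ on $[0,3]$, $\chi'<0$ on $(3,4)$ and $\chi=0$ on $[4,\infty)$. For $a\geq0$, let $h$ be the even function that vanishes on $[-3,3]$ and solves
\[
 h'-th''=(1-\chi)\Bigl(\frac at-t\Bigr)\qquad\text{for }t>0.
\]
We set
\begin{equation}\label{eq:ua}
 u_a=\tfrac12(z^2+a\rho^2)\log\rho+\rho^2h(t).
\end{equation}
For $t\geq4$ we have $h=\frac12(t^2+a)\log t+c_1t^2+c_2$ with real constants $c_1,c_2$. Hence near the $z$-axis,
\[
 u_a=\tfrac12(z^2+a\rho^2)\log|z|+c_1z^2+c_2\rho^2 .
\]
Thus $u_a$ is smooth on $\R^3\setminus\{0\}$ and $\cG$-invariant, and
\begin{equation}\label{eq:scale}
 u_a(kx)=k^2\bigl(u_a(x)+\tfrac12(Q_ax\cdot x)\log k\bigr)\qquad\text{for }k>0.
\end{equation}
The linear map $\pi_a\colon\Sym(3)\to\mathbb E$,
\[
 \pi_aM=\Bigl(\tfrac12(M_{11}+M_{22})-aM_{33},\ M_{13}+iM_{23},\ M_{11}-M_{22}+2iM_{12}\Bigr),
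\]
has kernel $\R Q_a$. By \eqref{eq:scale}, $N_a:=\pi_a(D^2u_a)$ is a smooth map on $\PP$. It is a polynomial in $a$.

\begin{lemma}\label{lem:N}
The map $N_a$ is the profile $(X_a,p_a,Y_a)$, where
\[
 p_a=t\chi+\frac at(1-\chi),\qquad Y_a=(a-t^2)\chi,\qquad
 X_a'=\frac{p_a-tp_a'}2+a\,\frac{p_a'-1}t .
\]
In particular $X_0'=-\frac12t^2\chi'$, and as a map into $\mathbb E$,
\begin{equation}\label{eq:caps}
 N_a=\begin{cases}
 \bigl(a,\ te^{i\phi},\ (a-t^2)e^{2i\phi}\bigr),&t\leq3,\\[2pt]
 \bigl(X_a(\infty)+\frac12a^2|w|^2,\ aw,\ 0\bigr),&t\geq4.
 \end{cases}
\end{equation}
\end{lemma}
\begin{proof}
In the cylindrical frame, the nonzero entries of the Hessian of $v=u_a$ are
\begin{align*}
 v_{\rho\rho}&=a\log\rho+\tfrac32a-\tfrac12t^2+2h-2th'+t^2h'',& v_{\rho z}&=t+h'-th'',\\
 v_\rho/\rho&=a\log\rho+\tfrac12a+\tfrac12t^2+2h-th',& v_{zz}&=\log\rho+h''.
\end{align*}
Put $k=h'-th''$, so that $k'=-th'''$. Then $p_a=v_{\rho z}=t+k$ and $Y_a=v_{\rho\rho}-v_\rho/\rho=a-tp_a$. Moreover $X_a=a+2h-th'-\frac12tk-ah''$, whence $X_a'=\frac12(k-tk')+ak'/t$. The stated formulas follow.
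\end{proof}

Next we write down the equation. Given a profile $\Sigma=(A,S,Z)$, define the matrix field $\widehat\Sigma\colon\PP\to\Sym(3)$ by
\[
 \widehat\Sigma:M=\ip\Sigma{\pi_aM}\qquad\text{for all }M\in\Sym(3).
\]
It is $\cG$-equivariant and satisfies $\widehat\Sigma:Q_a=0$.

\begin{lemma}\label{lem:eq}
For $0<t<\infty$,
\[
 \rho^2\divdiv\widehat\Sigma=-t\,J[\Sigma]'-aA'',\qquad\text{where}\quad J[\Sigma]:=S'-\tfrac t2(A'+Z')+Z.
\]
\end{lemma}
\begin{proof}
The nonzero cylindrical entries of $\widehat\Sigma$ are
\[
 \widehat\Sigma_{\rho\rho}=\tfrac12(A+Z),\qquad\widehat\Sigma_{\phi\phi}=\tfrac12(A-Z),\qquad\widehat\Sigma_{\rho z}=\tfrac12S,\qquad\widehat\Sigma_{zz}=-aA.
\]
On functions of $t$ we have $\rho\partial_\rho=-t\partial_t$ and $\rho\partial_z=\partial_t$. Hence $\dv\widehat\Sigma=\rho^{-1}(b_1e_\rho+b_2e_z)$, where $b_1=J[\Sigma]-\frac12S'$ and $b_2=\frac12(S-tS')-aA'$. The divergence of this vector field is $\rho^{-2}(b_2'-tb_1')$.
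\end{proof}

Finally we compute the separation. For profiles $\Sigma=(A,S,Z)$ and $N=(X,p,Y)$, the form $\ip\Sigma{\mathrm dN}=(AX'+Sp'+\frac12ZY')\dd t$ is closed. From now on we write
\[
 \omega=(t,\phi),\qquad\omega'=(s,\phi'),\qquad\gamma=\cos(\phi'-\phi).
\]
Then \eqref{eq:sep} gives
\begin{equation}\label{eq:split}
 \cD[\Sigma,N]=\cM(t,s)+S(t)p(s)(1-\gamma)+Z(t)Y(s)(1-\gamma^2),
\end{equation}
where $\cM$ is the separation for $\phi=\phi'$. Integrating by parts,
\begin{equation}\label{eq:mer}
 \cM(t,s)=\int_t^s\ip{\Sigma'(\theta)}{N(s)-N(\theta)}\dd\theta .
\end{equation}
We shall express $\cM$ for $N=N_0$ in terms of
\begin{equation}\label{eq:R}
\begin{split}
 R(\theta,s)&:=2\bigl(X_0(s)-X_0(\theta)\bigr)+\theta^2\bigl(\chi(s)-\chi(\theta)\bigr)\\
 &\phantom{:}=\int_\theta^s(\theta^2-\xi^2)\chi'(\xi)\dd\xi .
\end{split}
\end{equation}
Since $\chi'\leq0$, we have $R\geq0$ for either order of $\theta$ and $s$. The inequality is strict if $\theta\neq s$ and the interval between them meets $(3,4)$.

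\begin{lemma}\label{lem:mer}
Let $N=N_0$.
\begin{enumerate}
\item[(i)] If $Z=0$ and $tA'=2S'$, then
\[
 \cM(t,s)=\int_t^s\frac{S'(\theta)}\theta\,\Gamma(\theta,s)\dd\theta,\qquad
 \Gamma(\theta,s):=R(\theta,s)+\theta(s-\theta)\chi(s).
\]
\item[(ii)] If $\Sigma=(-t^{-2},t^{-1},t^{-2})$ for $t\geq2$, then for $t,s\geq2$,
\[
 \cM(t,s)=\frac{R(t,s)}{2t^2}+\frac12\Bigl(1-\frac st\Bigr)^2\chi(s).
\]
\end{enumerate}
The formulas extend to $t=\infty$ and $s=\infty$ by continuity.
\end{lemma}
\begin{proof}
In case (i), the integrand in \eqref{eq:mer} is $S'(\theta)/\theta$ times
\[
 2(X_0(s)-X_0(\theta))+\theta\bigl(s\chi(s)-\theta\chi(\theta)\bigr)=\Gamma(\theta,s).
\]
In case (ii),
\[
 AX_0'+Sp_0'+\tfrac12ZY_0'=\tfrac12\chi'+\Bigl(\frac\chi t+\chi'\Bigr)-\Bigl(\frac\chi t+\tfrac12\chi'\Bigr)=\chi',
\]
so we may take $f=\chi$ on $\{t\geq2\}$. Therefore
\[
 \cM=\chi(s)-\chi(t)+\frac{X_0(s)-X_0(t)}{t^2}-\frac{s\chi(s)-t\chi(t)}t+\frac{s^2\chi(s)-t^2\chi(t)}{2t^2},
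\]
which is the stated expression by \eqref{eq:R}.
\end{proof}

\section{A non-degenerate stress field}\label{sec:stress}
The following proposition is the core of the paper.

\begin{proposition}\label{prop:key}
There exist $a>0$ and a profile $\Sigma_a$ such that $\divdiv\widehat\Sigma_a=0$ in $\R^3\setminus\{0\}$ and
\[
 \cD[\Sigma_a,N_a]\geq c\,d^2\qquad\text{on }\PP\times\PP.
\]
\end{proposition}

We first treat $a=0$, by combining two profiles with $J=0$. Choose a smooth function $S_1$ as follows:
\begin{itemize}
\item $S_1=0$ on $[0,1]$ and $S_1=1$ on $[3,20]$;
\item on $(1,3)$, the derivative $S_1'$ is positive and symmetric about $t=2$;
\item $S_1'\leq0$ on $[20,\infty)$, and $S_1=20/t$ for $t\geq40$.
\end{itemize}
Note that $S_1(t)\geq1/t$ for $t\geq2$. Choose also a smooth $S_2\geq0$ with $S_2=0$ on $[0,\frac32]$ and $S_2=1/t$ for $t\geq2$. Set
\[
 \Sigma^1=\Bigl(\int_0^t\frac{2S_1'(\theta)}\theta\dd\theta,\ S_1,\ 0\Bigr),\qquad
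 \Sigma^2=(S_2',\ S_2,\ -S_2').
\]
These are profiles with $J[\Sigma^1]=J[\Sigma^2]=0$. Write $\cD^i=\cD[\Sigma^i,N_0]$, and let $\cM^i$ be the corresponding term in \eqref{eq:split}.

\begin{lemma}\label{lem:first}
We have $\cM^1\geq0$ and $\cD^1\geq0$. Moreover, $\cD^1$ is strict wherever $\max\{t,s\}>1$ and $\min\{t,s\}<3$.
\end{lemma}
\begin{proof}
By \eqref{eq:split} and Lemma \ref{lem:mer}(i),
\[
 \cD^1=I_++I_-+S_1(t)\,s\chi(s)(1-\gamma),
\]
where $I_+$ and $I_-$ are the contributions to $\cM^1$ of $\theta\in(1,3)$ and of $\theta>20$, respectively.

Let $\theta\in(1,3)$. If $s\leq3$, then $\Gamma(\theta,s)=\theta(s-\theta)$. If $s>3$, then $\Gamma(\theta,s)\geq R(\theta,s)>0$. So $\Gamma(\theta,s)$ has the sign of $s-\theta$. Hence $I_+\geq0$, with strict inequality if $t\neq s$ and the interval between them meets $(1,3)$.

Let $\theta>20$. If $s\geq4$, then $\Gamma(\theta,s)=0$. Thus $I_-$ vanishes unless $s<4$ and $t>20$. In that case $R(\theta,s)\geq(\theta^2-16)\chi(s)$, and so
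\[
 I_-=\int_{20}^t\frac{|S_1'(\theta)|}\theta\,\Gamma(\theta,s)\dd\theta\geq\chi(s)\int_{20}^t\frac{|S_1'(\theta)|}\theta(\theta s-16)\dd\theta.
\]
This is nonnegative if $s\geq1$. If $s<1$, it is at least $-\frac45$, while
\[
 I_+=\int_1^3S_1'(\theta)(\theta-s)\dd\theta=2-s>1.
\]
This proves $\cM^1\geq0$ and $\cD^1\geq0$, as well as the asserted strictness when $t\neq s$. For $t,s\in(1,3)$ we have
\[
 \cD^1=\int_t^sS_1'(\theta)(s-\theta)\dd\theta+S_1(t)s(1-\gamma),
\]
which is also strict when $t=s$.
\end{proof}

Adding a small multiple of $\Sigma^2$ reduces the degenerate set to
\[
 \mathcal C=\{t,s\leq1\}\cup\{t,s\geq4\}\subset\PP\times\PP .
\]

\begin{lemma}\label{lem:second}
For small $\eps>0$, the function $\cD_0:=\cD^1+\eps\cD^2$ is nonnegative, and it is strict outside $\mathcal C$.
\end{lemma}
\begin{proof}
We distinguish three regions. Where $\max\{t,s\}<\frac32$, we have $\cD^2=0$ and Lemma \ref{lem:first} applies.

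On a neighborhood of the compact set $\{\max\{t,s\}\geq\frac32,\ \min\{t,s\}\leq2\}$, Lemma \ref{lem:first} gives $\cD^1\geq cd^2$. Hence $\cD_0\geq\frac c2d^2$ there when $\eps$ is small.

It remains to consider $t,s>2$. The last two terms in \eqref{eq:split} add up to
\[
 s\chi(s)(1-\gamma)\Bigl(S_1(t)+\frac\eps t-\frac{\eps s(1+\gamma)}{t^2}\Bigr).
\]
This vanishes unless $s<4$, and then $s(1+\gamma)/t^2\leq4/t\leq4S_1(t)$. For $\eps\leq\frac18$, Lemma \ref{lem:mer}(ii) and $\cM^1\geq0$ therefore give
\[
 \cD_0\geq\frac{\eps R(t,s)}{2t^2}+\frac\eps2\Bigl(1-\frac st\Bigr)^2\chi(s)+\frac12S_1(t)\,s\chi(s)(1-\gamma)\geq0.
\]
If $s<4$, the last two terms yield strictness, also when $t=\infty$. If $t<4\leq s$, then $R(t,s)>0$.
\end{proof}

We can now let $a$ become positive.

\begin{proof}[Proof of Proposition \ref{prop:key}]
Fix $\eps$ as in Lemma \ref{lem:second} and write $\Sigma^1+\eps\Sigma^2=(A,S,Z)$. This profile vanishes for $t\leq1$.

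\emph{Step 1: solving the equation.} Let
\[
 V(t)=t\int_t^\infty\frac{A'(\theta)}{\theta^2}\dd\theta,\qquad\text{so that}\qquad V''=-\frac{A''}t.
\]
For $t\geq40$, the function $V$ is a multiple of $t^{-3}$. For $t\leq1$ we have $V=jt$, where integration by parts gives
\begin{equation}\label{eq:j}
 j=\int_0^\infty\Bigl(\frac{2S_1'}{\theta^3}+\frac{\eps S_2''}{\theta^2}\Bigr)\dd\theta=6\int_0^\infty\frac{S}{\theta^4}\dd\theta>0.
\end{equation}
For $k=0,2$, choose $\beta_k\in C_c^\infty([0,2))$ with $\beta_k=t^k$ on $[0,1]$ and $\int_0^2\beta_k=0$. Put
\[
 \zeta=a\beta_0-\beta_2,\qquad W=\frac t2\zeta-\frac32\int_0^t\zeta .
\]
Then $W'-\frac t2\zeta'+\zeta=0$. Moreover $W=-at$ on $[0,1]$ and $W=0$ for $t\geq2$. Define the profile
\[
 \Sigma_a=(A,\ S+aV+aW,\ Z+a\zeta).
\]
It satisfies $J[\Sigma_a]=aV'$. By Lemma \ref{lem:eq}, evenness and continuity, $\divdiv\widehat\Sigma_a=0$ in $\R^3\setminus\{0\}$.

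Both $\Sigma_a$ and $N_a$ are polynomials in $a$ whose coefficients are profiles. Hence
\begin{equation}\label{eq:exp}
 \cD_a:=\cD[\Sigma_a,N_a]=\cD_0+a\dot\cD+O(a^2d^2),
\end{equation}
where $\dot\cD$ is a sum of two separations. We now examine $\dot\cD$ on the two parts of $\mathcal C$.

\emph{Step 2: the equatorial band.} For $t\leq1$, write $P=te^{i\phi}$ and $Y=(a-t^2)e^{2i\phi}$. As maps into $\mathbb E$, we have $N_a=(a,P,Y)$ and $\Sigma_a=(0,a(j-a)P,aY)$ there. Therefore
\begin{equation}\label{eq:band}
 \cD_a=\frac{a(j-a)}2|P(\omega')-P(\omega)|^2+\frac a4|Y(\omega')-Y(\omega)|^2\qquad\text{for }t,s\leq1.
\end{equation}
It follows that $\dot\cD\geq\frac j2|P(\omega')-P(\omega)|^2$ on this set. By \eqref{eq:j}, $\dot\cD$ is strict there, except possibly where $t=s=0$.

For $a>0$, the map $(P,Y)$ embeds the M\"obius band $\{t\leq1\}$. Indeed, $P$ vanishes only on the equator and is an embedding away from it. On the equator, $Y=ae^{2i\phi}$ is injective, and the derivatives of $(P,Y)$ in $t$ and $\phi$ are $(e^{i\phi},0)$ and $(0,2iae^{2i\phi})$. Thus, for $0<a<j$, \eqref{eq:band} gives $\cD_a\geq c(a)d^2$ on $\{t,s\leq1\}$.

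\emph{Step 3: the polar cap.} On the disc $\{t\geq4\}=\{|w|\leq\frac14\}$, \eqref{eq:caps} shows that $N_0$ is constant and $\partial_aN_a|_{a=0}=(\mathrm{const},w,0)$. For pairs in this disc we therefore have
\[
 \dot\cD=\Phi(w')-\Phi(w)-D\Phi(w)\cdot(w'-w),
\]
where $\Phi$ is a smooth radial function with $D\Phi=S(t)e^{i\phi}$. Here $S=S_1+\eps/t$, with $S_1\geq0$ and $S_1'\leq0$. So the eigenvalues $-t^2S'(t)$ and $tS(t)$ of $D^2\Phi$ are both at least $\eps$. Hence $\dot\cD\geq\frac\eps2|w'-w|^2$, and $\dot\cD$ is strict on $\{t,s\geq4\}$.

\emph{Step 4: conclusion.} Let $U=\{t,s<\frac12\}$. By Steps 2 and 3, $\dot\cD\geq cd^2$ on an open neighborhood $O$ of the compact set $\mathcal C\setminus U$. Since $\cD_0\geq0$, \eqref{eq:exp} gives $\cD_a\geq(ca-Ca^2)d^2$ on $O$. On the compact complement of $O\cup U$, Lemma \ref{lem:second} gives $\cD_0\geq cd^2$, and so $\cD_a\geq(c-Ca)d^2$. The set $U$ is covered by Step 2. Any sufficiently small $a>0$ thus has the required property.
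\end{proof}

\section{Proof of main results}\label{main}
We begin with an extension lemma. It is a variant of \cite[Lemma 2.1]{MS16} with control at infinity; see also \cite[Lemma 5.1]{BS26}. We include a proof, which obtains the smoothness of the envelope as in \cite[Section 3]{GT26}.

\begin{lemma}\label{lem:ext}
Let $\Sigma,N\colon\PP\to\R^q$ be smooth, with $\ip\Sigma{\mathrm dN}=\mathrm df$ and $\cD[\Sigma,N]\geq cd^2$. Then $N$ is an embedding. Moreover, there are $\mu>0$ and $H\in C_c^\infty(\R^q)$ such that $G(\xi)=\mu|\xi|^2+H(\xi)$ satisfies
\[
 D^2G\geq\mu,\qquad G\circ N=f,\qquad DG\circ N=\Sigma .
\]
\end{lemma}
\begin{proof}
Adding $\cD(\omega,\omega')$ and $\cD(\omega',\omega)$ gives
\[
 2cd^2\leq\ip{\Sigma(\omega')-\Sigma(\omega)}{N(\omega')-N(\omega)}\leq Cd\,|N(\omega')-N(\omega)|,
\]
so $N$ is an embedding. Choose $\mu>0$ with $\mu|N(\omega')-N(\omega)|^2\leq\frac c2d^2$, and set
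\[
 \Psi(\omega,\xi)=f(\omega)+\ip{\Sigma(\omega)}{\xi-N(\omega)}+\mu|\xi-N(\omega)|^2.
\]
Then $\Psi(\omega,N(\omega'))\leq f(\omega')-\frac c2d^2$. So $\Psi(\cdot,N(\omega'))$ has a unique, nondegenerate maximum at $\omega'$. By compactness and the implicit function theorem, $\overline G=\max_\omega\Psi(\omega,\cdot)$ is smooth near $N(\PP)$, with $\overline G\circ N=f$ and $D\overline G\circ N=\Sigma$.

The function $H_1=\overline G-\mu|\cdot|^2$ is a maximum of affine functions with bounded slopes. It is therefore convex and Lipschitz. Let $\eta$ be a cutoff equal to $1$ near $N(\PP)$ and compactly supported in the open set where $H_1$ is smooth. Let $H_1^\delta$ be the mollification of $H_1$ at scale $\delta$. For small $\delta$, the function
\[
 H_2=H_1^\delta+\eta(H_1-H_1^\delta)
\]
is smooth and Lipschitz, equals $H_1$ near $N(\PP)$, and satisfies $D^2H_2\geq-\mu/2$. Finally take $H=H_2\,\tilde\eta(\cdot/k)$, where $0\leq\tilde\eta\leq1$ is a cutoff equal to $1$ on the unit ball. Then $D^2H\geq-\mu/2-C/k$, and a large $k$ completes the proof.
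\end{proof}

We next turn a function on $\Sym_0(3)$ into an integrand. Fix a smooth function $\vartheta>0$ on $\R$ with $\vartheta(v)=|v|$ for $|v|\geq\frac12$. Given $\alpha\geq0$, $\kappa>0$ and $G$ on $\Sym_0(3)$, define
\begin{equation}\label{eq:F}
 F(M)=\tau^2G\Bigl(\frac{M^\circ}\tau\Bigr)+\frac\kappa2\ell^2,\qquad \ell=\tfrac16\tr M,\quad\tau=\vartheta(1-\alpha\ell).
\end{equation}

\begin{lemma}\label{lem:conv}
Let $G=\mu|\cdot|^2+H$ satisfy $D^2G\geq\mu/2$, where $H$ is smooth, supported in $\{|\xi|\leq k\}$, and $\|H\|_{C^2}\leq k$. There are $\alpha_1,\lambda,\Lambda>0$, depending only on $\mu,k,\kappa$, such that \eqref{eq:F} satisfies \eqref{eq:ell} for all $\alpha\in[0,\alpha_1]$.
\end{lemma}
\begin{proof}
We have $F=\mu|M^\circ|^2+\frac\kappa2\ell^2+\tau^2H(\xi)$ with $\xi=M^\circ/\tau$. Also $|\tau_\ell|\leq C\alpha$ and $|\tau\tau_{\ell\ell}|\leq C\alpha^2$. The blocks of $D^2F$ are
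\begin{align*}
 F_{M^\circ M^\circ}&=D^2G(\xi),\qquad F_{M^\circ\ell}=\tau_\ell\,(DH-D^2H\,\xi)=O(\alpha),\\
 F_{\ell\ell}&=\kappa+\tau_\ell^2\bigl(2H-2DH:\xi+D^2H[\xi,\xi]\bigr)+\tau\tau_{\ell\ell}(2H-DH:\xi)\\
 &=\kappa+O(\alpha^2).
\end{align*}
The claim follows from Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: normalization.} Fix $a$ and $\Sigma_a$ as in Proposition \ref{prop:key}. Let $T=Q_a^{-1/2}$ and
\[
 v_0(x)=2u_a(Tx),\qquad\sigma(x)=T^{-1}\widehat\Sigma_a(Tx)T^{-1}.
\]
By \eqref{eq:scale}, $v_0=r^2(\log r-g(\omega))$ for a smooth $\cG$-invariant function $g$. The field $\sigma$ is trace-free and equivariant, and $\divdiv\sigma=0$ away from the origin. Let $\nu_0=(D^2v_0)^\circ$, which is a map on $\PP$. Since
\[
 \sigma(x):\nu_0(x')=2\ip{\Sigma_a(Tx)}{N_a(Tx')},
\]
and $T$ induces a diffeomorphism of $\PP$, we have $\cD[\sigma,\nu_0]\geq cd^2$.

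By Lemma \ref{lem:ext}, $\nu_0$ is an embedding, and there is $G_0=\mu|\cdot|^2+H_0$ on $\Sym_0(3)$ with $H_0\in C_c^\infty$, $D^2G_0\geq\mu$ and $DG_0(\nu_0)=\sigma$. Averaging over $\cG$ preserves these properties, so we may assume that $G_0$ is invariant.

\emph{Step 2: the equation for $G$.} For small $\alpha>0$ let $L_\alpha=(1-r^{-\alpha})/\alpha$, and let $L_0=\log r$. Set
\[
 v_\alpha=r^2L_\alpha-r^{2-\alpha}g(\omega).
\]
Since $r\partial_rL_\alpha=r^{-\alpha}$, we have $D^2v_\alpha=2L_\alpha I+r^{-\alpha}M_\alpha(\omega)$, where $M_\alpha$ is smooth on $\PP$, equivariant, and polynomial in $\alpha$. Put
\[
 m_\alpha=\tfrac16\tr M_\alpha,\qquad\tau_\alpha=1-\alpha m_\alpha,\qquad\nu_\alpha=M_\alpha^\circ/\tau_\alpha .
\]
For small $\alpha$, we have $\tau_\alpha\geq\frac12$, and $\nu_\alpha$ is an embedding of $\PP$ that depends smoothly on $\alpha$. At $M=D^2v_\alpha(x)$ with $0<r\leq1$, the quantities in \eqref{eq:F} are
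\begin{equation}\label{eq:vals}
 \ell=L_\alpha+r^{-\alpha}m_\alpha,\qquad\tau=1-\alpha\ell=r^{-\alpha}\tau_\alpha,\qquad M^\circ/\tau=\nu_\alpha .
\end{equation}
Therefore
\begin{equation}\label{eq:DF}
 DF(D^2v_\alpha)=r^{-\alpha}\tau_\alpha\Bigl[DG-\frac\alpha6\bigl(2G-DG:\nu_\alpha\bigr)I\Bigr]+\frac\kappa6\bigl(L_\alpha+r^{-\alpha}m_\alpha\bigr)I,
\end{equation}
where $G$ and $DG$ are evaluated at $\nu_\alpha$. Taking the double divergence of the two terms, we write
\[
 \divdiv DF(D^2v_\alpha)=r^{-2-\alpha}\bigl(\mathcal T_\alpha G+\kappa e_\alpha\bigr).
\]
Here $\mathcal T_\alpha G$ and $e_\alpha$ are functions on $\PP$, and $\mathcal T_\alpha G$ is linear in the pair $(G(\nu_\alpha),DG(\nu_\alpha))$. The functions $\mathcal T_\alpha G_0$ and $e_\alpha$ are invariant and depend smoothly on $\alpha$. By Step 1, $\mathcal T_0G_0=0$.

\emph{Step 3: correcting $G_0$.} Let $\Theta=\omega\otimes\omega-\frac13I$, and let $\psi$ be an invariant function on $\PP$. The one-form $\psi\,\Theta:\mathrm d\nu_\alpha$ is invariant under rotations and reflections in $\phi$. It is thus a function of $t$ times $\mathrm dt$, and is closed. Let $f_\psi$ be its primitive with zero mean. Then $f_\psi$ is invariant, and has one more derivative than $\psi$ in H\"older spaces.

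For $\xi$ near $\nu_\alpha(\PP)$, let $\nu_\alpha(\omega)$ be the point of $\nu_\alpha(\PP)$ nearest to $\xi$, and set
\[
 H_\psi(\xi)=\eta(\xi)\bigl[f_\psi(\omega)+\psi(\omega)\,\Theta(\omega):(\xi-\nu_\alpha(\omega))\bigr].
\]
Here $\eta$ is a fixed cutoff, equal to $1$ near $\nu_0(\PP)$ and supported in a small tubular neighborhood. For small $\alpha$,
\[
 H_\psi(\nu_\alpha)=f_\psi,\qquad DH_\psi(\nu_\alpha)=\psi\Theta,\qquad\|H_\psi\|_{C^2}\leq C\|\psi\|_{C^2}.
\]
Hence $\mathcal L_\alpha\psi:=\mathcal T_\alpha H_\psi$ is given by
\[
 \mathcal L_\alpha\psi=r^{2+\alpha}\divdiv\Bigl(r^{-\alpha}\tau_\alpha\Bigl[\psi\Theta-\frac\alpha6\bigl(2f_\psi-\psi\,\Theta:\nu_\alpha\bigr)I\Bigr]\Bigr).
\]
We regard $\mathcal L_\alpha$ as an operator between the invariant subspaces of $C^{2,1/2}(\PP)$ and $C^{0,1/2}(\PP)$. Then $\|\mathcal L_\alpha-\mathcal L_0\|\leq C\alpha$.

Since $\dv(\psi\,\omega\otimes\omega)=2\psi x/r^2$, and this field has divergence $2\psi/r^2$, we find
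\[
 \mathcal L_0=2-\tfrac13\Delta_{\mathbb S^2},
\]
which is invertible. So for small $\alpha$ we can solve
\[
 \mathcal L_\alpha\psi=-\mathcal T_\alpha G_0-\kappa e_\alpha,\qquad\|\psi\|_{C^{2,1/2}}\leq C(\alpha+\kappa).
\]
The operator $\mathcal L_\alpha$ is a second-order elliptic operator with smooth coefficients, plus a term involving at most two derivatives of $f_\psi$. Because $f_\psi$ gains one derivative, Schauder theory and induction show that $\psi$ is smooth.

Fix $\kappa>0$ so small that $G=G_0+H_\psi$ satisfies $D^2G\geq\mu/2$ whenever $\alpha\leq\kappa$. The support and the $C^2$ norm of $H_0+H_\psi$ are bounded independently of $\alpha$. By Lemma \ref{lem:conv}, there is $\alpha_0\in(0,\frac12)$ such that for $\alpha\in[0,\alpha_0]$ the integrand \eqref{eq:F} satisfies \eqref{eq:ell}, with constants independent of $\alpha$. By construction,
\[
 \divdiv DF(D^2v_\alpha)=0\qquad\text{in }B_1\setminus\{0\}.
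\]

\emph{Step 4: conclusion.} Both $D^2v_\alpha$ and $DF(D^2v_\alpha)$ are bounded by $Cr^{-1/2}$ in $B_1$, and hence lie in $L^2(B_1)$. Cutting a test function off in $B_\delta$ changes the integral in \eqref{eq:EL} by at most
\[
 C\delta^{-2}\int_{B_{\delta}}r^{-1/2}\dd x=O(\delta^{1/2}).
\]
So $v_\alpha$ solves \eqref{eq:EL} on $B_1$.

For $\alpha=0$ we take $u=v_0$. For $\alpha>0$ we take $u=r^2-\alpha v_\alpha=r^{2-\alpha}(1+\alpha g)$, and replace $F$ by
\begin{equation}\label{eq:affine}
 M\longmapsto\alpha^2F\bigl((2I-M)/\alpha\bigr),
\end{equation}
which satisfies \eqref{eq:ell} with the same constants. By density, \eqref{eq:EL} holds for all $\varphi\in W^{2,2}_0(B_1)$. Integrating the inequality
\[
 F(D^2u+D^2\varphi)\geq F(D^2u)+DF(D^2u):D^2\varphi+\frac\lambda2|D^2\varphi|^2
\]
then gives \eqref{eq:min}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
We add variables as in \cite[Corollary 1.2]{BS26}. Let $u$ and $F$ be as in Theorem \ref{thm:main}, and regard $u$ as a function of the first three variables of $\R^n$. For $M\in\Sym(n)$ with upper left $3\times3$ block $M'$, use the integrand $F(M')+\frac12(|M|^2-|M'|^2)$. It satisfies \eqref{eq:ell}. Its derivative at $D^2u$ has $DF(D^2u)$ as its only nonzero block, so \eqref{eq:EL} follows from Fubini's theorem. The singular set is as stated, because the three-dimensional Hessian is smooth away from the origin and unbounded near it.

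For the last assertion, the case $n=2$ is the result of \cite{Nec67,BW21} recalled in the introduction. When $n=1$, the function $F'(v'')$ is affine, so $v$ is smooth.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vec}]
In view of \eqref{eq:affine}, it suffices to treat $Dv_\alpha$, with $F$ as in \eqref{eq:F}. By \eqref{eq:DF}, the vector field $b=\dv DF(D^2v_\alpha)$ is odd and homogeneous of degree $-1-\alpha$ on $B_1\setminus\{0\}$. It is also divergence-free there. The skew-symmetric field
\[
 K_{ij}=\frac{b_ix_j-x_ib_j}{1-\alpha}
\]
therefore satisfies $\partial_jK_{ij}=b_i$. It is even and homogeneous of degree $-\alpha$. Since $\nu_\alpha$ embeds $\PP$, we can write $K=r^{-\alpha}\tau_\alpha\,\mathcal K(\nu_\alpha)$ for a smooth, compactly supported map $\mathcal K$ from $\Sym_0(3)$ to the skew-symmetric matrices.

Let $\eta$ be a cutoff on the skew-symmetric matrices, equal to $1$ near the origin. For $M$ symmetric and $E$ skew-symmetric, define
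\[
 \widetilde F(M+E)=F(M)+C_0|E|^2-\eta\Bigl(\frac E{\delta\tau}\Bigr)\,\tau\,\mathcal K\Bigl(\frac{M^\circ}\tau\Bigr):E,
\]
with $\tau$ as in \eqref{eq:F}. On the support of the last term we have $|E|\leq C\delta\tau$ and $|M^\circ|\leq C\tau$. Its second derivatives in $M$ are therefore bounded by $C\delta$, and its remaining second derivatives by a constant depending on $\delta$. Choosing first $\delta$ small and then $C_0$ large, we see that $\widetilde F$ is uniformly convex with bounded second derivatives.

By \eqref{eq:vals}, $D\widetilde F(D^2v_\alpha)=DF(D^2v_\alpha)-K$. This field is divergence-free in $B_1\setminus\{0\}$ and bounded by $Cr^{-1/2}$. The cutoff argument of Step 4 above shows that it is weakly divergence-free in $B_1$. Convexity now implies that $Dv_\alpha$ is a minimizer.
\end{proof}

\end{document}
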